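# The exact limit of active learning from a pool of linear size: Brownian query plans and a depletion threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** In pool-based active learning, an algorithm chooses sequentially which points of a given unlabelled sample to label. We study this problem for generalized linear models with Gaussian features when the dimension $d$, the pool size $N$ and the number of labels $n$ are proportional. For every log-concave model with finitely many label values, we determine the limit of the smallest Bayes risk over all algorithms. The limit is given by a linear program whose variable describes when to stop a Brownian motion. For halfspaces with Gaussian noise or no noise, uncertainty sampling in small batches solves this program at every budget and pool size. For the perceptron we find a phase transition. If $N/d$ is at least an explicit threshold, every label can halve the version space to leading order, and enlarging the pool brings no gain. Below the threshold both statements fail. At test error $\varepsilon$, the threshold is asymptotic to $1/(2\varepsilon\log 2)$.

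## 1. Introduction

In many applications unlabelled examples are cheap and labels are expensive. Active learning lets the statistician decide which examples to label in the light of the labels already seen. The examples usually come from a fixed pool, so a good strategy gradually uses up the points that it prefers. The attainable accuracy therefore depends on two resources, the labels and the pool.

The basic example is the perceptron. An unknown vector $\theta\in\mathbb R^d$ assigns the label $\operatorname{sign}\langle x_i,\theta\rangle$ to each of $N$ Gaussian points. An algorithm sees all the points, requests $n$ labels one at a time, and then predicts the label of a new point. We ask for the smallest possible error when
$$N/d\to\beta,\qquad n/d\to\alpha,\qquad 0<\alpha\le\beta<\infty .$$

Cui, Saglietti and Zdeborová [8] posed the question of optimal performance in this regime. Using the non-rigorous replica method, they computed how informative the best subset of $n$ points is. This bounds every algorithm, but it counts subsets that can be found only by someone who already knows the labels. For algorithms that see only the labels they request, their benchmark is that each label can at best halve the volume of the consistent hypotheses. Their simulations place a form of uncertainty sampling close to these benchmarks. This leaves three questions. What is the optimal error? Which algorithm attains it? Can a pool of linear size support volume halving at all? We answer all three.

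### 1.1. Our contributions

1. We find the limit of the optimal estimation error and test error for all $\alpha,\beta$ and all log-concave models with finitely many label values (Theorem 3.3). The lower bound holds for every algorithm, with no restriction on computation. The answer is a linear program in one space variable and one time variable.

2. For halfspaces with any offset and any level of Gaussian noise, we show that uncertainty sampling is optimal as its batches shrink (Theorem 3.4). The same rule works for all budgets, and its analysis gives a recursion for the optimal curve.

3. For the perceptron, we identify the exact pool size $\beta_c(\alpha)$ below which depletion costs accuracy (Theorem 3.5). It is also the exact threshold for volume halving.

4. We derive two equations that every algorithm obeys in the limit, a fixed point equation for its accuracy and a conservation law for the pool (Proposition A.1).

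**Organization.** Section 2 gives the model and reviews earlier work. Section 3 states the results, Section 4 explains the main ideas, and Section 5 lists open questions. The appendices contain the proofs.

### 1.2. Notation

We write $Z$ for a standard normal variable, with density $\phi$ and distribution function $\Phi$. Put $\gamma_v=N(0,v)$ and $\gamma_0=\delta_0$. The operator $P_v$ is convolution with $\gamma_v$, acting on functions or measures. By characteristic functions, it is injective on finite measures. For a measure $\nu$, we write $\nu(f)=\int f\,d\nu$ and $|\nu|=\nu(1)$. Convergence of measures is weak convergence. Logarithms are natural unless a base is shown.

## 2. Setup

Let $\theta\sim N(0,I_d)$. Independently, let $x_1,\dots,x_N$ be i.i.d. $N(0,I_d/d)$, and put $z_i=\langle x_i,\theta\rangle$. Given these, the labels are independent, with
$$\mathbb P(y_i=y\mid\theta,x_1,\dots,x_N)=\ell_y(z_i),\qquad y\in\mathcal Y .$$
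We assume throughout that $\mathcal Y$ is finite and that the functions $\ell_y:\mathbb R\to[0,1]$ are log-concave and sum to one. None vanishes almost everywhere, and at least one is monotone and not almost everywhere constant. This covers the perceptron, probit and logistic regression with any intercept, their ordinal versions, and quantized linear measurements.

An *algorithm* chooses distinct indices $i_1,i_2,\dots$. The index $i_{t+1}$ is measurable with respect to the $\sigma$-field $\mathcal F_t$ generated by the pool, an independent random seed, and $y_{i_1},\dots,y_{i_t}$. We continue every algorithm until all $N$ points are labelled, and evaluate it at step $n\le N$. A time index larger than $N$ is read as $N$.

Given $\mathcal F_t$, the law of $\theta$ is
$$\mu_t(d\theta)=\frac1{\mathrm{Vol}_t}\prod_{s\le t}\ell_{y_{i_s}}(\langle x_{i_s},\theta\rangle)\;N(0,I_d)(d\theta).$$
For the perceptron, $\mathrm{Vol}_t$ is the Gaussian volume of the version space, the set of vectors consistent with the observed labels. Let $m_t$ be the mean of $\mu_t$, and define
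$$v_t=d^{-1}\operatorname{tr}\operatorname{Cov}(\mu_t),\qquad q_t=1-v_t .$$
We call $q_t$ the *overlap*, $\langle x_i,m_t\rangle$ the *score* of point $i$, and $z_i$ its *margin*.

The *estimation risk* of an $\mathcal F_n$-measurable estimator is $d^{-1}\mathbb E|\hat\theta-\theta|^2$. The *test error* of an $\mathcal F_n$-measurable classifier is its probability of mislabelling a fresh example.

### 2.1. Background

**Rates for halfspaces.** Given enough unlabelled data, order $d\log(1/\varepsilon)$ labels are necessary and sufficient to learn a homogeneous halfspace to error $\varepsilon$ under spherical or isotropic log-concave features [1, 9, 12]. These results leave the constants open, so they do not determine the error at fixed $\alpha$ and $\beta$.

**Exact asymptotics for given procedures.** The Bayes risk of passive learning was predicted in [15] and proved in [2]. Seung, Opper and Sompolinsky [19] analysed query by committee with an unlimited supply of points by the replica method. Their self-consistent equations are the precursor of Proposition A.1(ii). One round of selection using an auxiliary estimator is treated in [14, 21]. Cui and Lu [6] rigorously analyse two-stage empirical risk minimization on a shared pool. Cui, Mignacco and Mori [7] optimize selection schedules for an online learner within a class of policies.

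**Limits over all algorithms.** The closest work is [8], described above. For linear Gaussian bandits with finitely many fresh arms per round, Singhvi, Zou and Bhattacharjee [20] prove a limit for the posterior variance that is uniform over policies. In their model, selection has no first-order effect on learning.

**What is different here.** In our setting selection changes the risk at first order. There are linearly many rounds, and each decision may depend on the whole pool. A point passed over in one round remains available later, with a law shaped by all the earlier decisions.

## 3. Main Results

For $v\in(0,1]$ and $q\in[0,1)$, put $p_y(v,\omega)=P_v\ell_y(\omega)$ and
$$j_q(\omega)=(1-q)\sum_y\frac{(\partial_\omega p_y(1-q,\omega))^2}{p_y(1-q,\omega)},\qquad H(v,\omega)=-\sum_yp_y(v,\omega)\log p_y(v,\omega).$$
If $z\sim N(\omega,1-q)$ has label $y$, then $j_q(\omega)=\operatorname{Var}(\mathbb E[z\mid y])/\operatorname{Var}(z)$. This is the fraction of the variance that the label explains. We first record some properties of these functions.

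**Lemma 3.1.**

(a) We have $0<j_q\le1$. For each $c>0$, both $j_{1-v}(\omega)$ and $H(v,\omega)$ are uniformly continuous on $[c,1]\times\mathbb R$. The function $H(v,\cdot)$ is $|\mathcal Y|v^{-1/2}$-Lipschitz.

(b) For $0<u\le v\le1$, we have $\partial_u[P_{v-u}H(u,\cdot)]=P_{v-u}j_{1-u}/(2u)$.

(c) For fixed $r$, the function $P_{q-r}j_q$ is nonincreasing in $q\in[r,1)$ and tends to zero uniformly as $q\uparrow1$.

Consequently, if a finite measure $\rho$ satisfies $\rho(j_r)\ge r$, then
$$(P_{q-r}\rho)(j_q)=q \tag{3.1}$$
has exactly one root in $[r,1)$. Let $q_\beta$ be the root for $r=0$ and $\rho=\beta\delta_0$, so that $\beta\gamma_{q_\beta}(j_{q_\beta})=q_\beta$. This is the known overlap obtained by labelling the whole pool [2].

**Definition 3.2 (Plan).** For a finite measure $\nu$ on $[0,1)\times\mathbb R$, put
$$\nu_q=\int_{[0,q]\times\mathbb R}P_{q-s}\delta_\omega\;\nu(ds,d\omega).$$
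We call $\nu$ a *plan* if $\nu_q\le\beta\gamma_q$ for all $q\in[0,1)$. It *reaches* $q^*$ if $\nu_q(j_q)\ge q$ for all $q\in[0,q^*]$. Define
$$Q(\alpha,\beta)=\sup\{q^*:\text{some plan with }|\nu|\le\alpha\text{ reaches }q^*\}.$$

For fixed $q^*$, minimizing $|\nu|$ under these constraints is a linear program. To interpret it, think of the score of a pool point as a Brownian motion $B_q$ whose clock is the overlap. Suppose the point is labelled at a stopping time $T$. Then $\beta$ times the law of $(T,B_T)$ on $\{T<1\}$ is a plan, and the condition for reaching $q^*$ reads
$$\beta\,\mathbb E\big[j_q(B_q)\,\mathbf 1\{T\le q\}\big]\ge q,\qquad q\le q^*.$$
The inequality defining a plan is of the type that describes stopping distributions in Rost's theory [18], although we do not use that theory.

**Theorem 3.3.** *Let $N/d\to\beta$ and $n/d\to\alpha\in(0,\beta]$, and write $Q=Q(\alpha,\beta)$.*

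(i) *For every sequence of algorithms and every $\varepsilon>0$, $\mathbb P(q_n>Q+\varepsilon)\to0$.*

(ii) *Some sequence of algorithms has $q_n\to Q$ in probability.*

(iii) *The smallest estimation risk converges to $1-Q$. The smallest test error converges to $\mathrm{err}(Q)$, where*
$$\mathrm{err}(q)=1-\mathbb E\max_yp_y(1-q,\sqrt q\,Z).$$

(iv) *The supremum defining $Q$ is attained, and $Q<q_\beta$ whenever $\alpha<\beta$.*

Part (iv) says that leaving any positive fraction of the pool unlabelled increases the estimation risk. For the perceptron, $\mathrm{err}(q)=\pi^{-1}\arccos\sqrt q$. In that model the Bayes test error is also the minimax test error, since randomly rotating the pool makes the risk independent of $\theta$.

We next solve the program for halfspaces. Let $y_i=\operatorname{sign}(z_i-b+\sigma Z_i)$, with $b\in\mathbb R$, $\sigma\ge0$ and independent standard normal $Z_i$. Then
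$$j_q(\omega)=\frac{1-q}{1-q+\sigma^2}\,\psi\Big(\frac{\omega-b}{\sqrt{1-q+\sigma^2}}\Big),\qquad\psi=\frac{\phi^2}{\Phi(1-\Phi)}. \tag{3.2}$$
*Uncertainty sampling with batch fraction $\kappa$* repeatedly labels the $\lfloor\kappa d\rfloor$ unlabelled points whose current scores are closest to $b$.

Its limit is the following recursion. Start from $r_0=0$ and $\zeta_0^-=0$. As long as $(k+1)\kappa\le\beta$:

- obtain $\zeta_k$ by adding to $\zeta_k^-$ the portion of $\beta\gamma_{r_k}-\zeta_k^-$ of mass $\kappa$ that lies closest to $b$;
- let $r_{k+1}$ be the root of (3.1) with $r=r_k$ and $\rho=\zeta_k$;
- put $\zeta_{k+1}^-=P_{r_{k+1}-r_k}\zeta_k$.

**Theorem 3.4.** *Under uncertainty sampling with batch fraction $\kappa$, we have $q_{k\lfloor\kappa d\rfloor}\to r_k$ in probability whenever $k\kappa\le\beta$. For all $0<\alpha\le\beta$,*
$$\lim_{\kappa\downarrow0}r_{\lfloor\alpha/\kappa\rfloor}=Q(\alpha,\beta).$$

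Finally, consider the perceptron, for which $b=\sigma=0$. Put $K(w)=\mathbb E\,\psi(\sqrt{e^w-1}\,Z)$. We show in Appendix A.4 that
$$\int_0^uK(u-w)\,a(w)\,dw=1-e^{-u},\qquad u\ge0, \tag{3.3}$$
has a unique continuous solution $a$, which is positive and tends to $1/(2\log2)$. Define $u_\alpha$ by $\int_0^{u_\alpha}a=\alpha$, and put
$$Q_\infty(\alpha)=1-e^{-u_\alpha},\qquad\beta_c(\alpha)=\max_{0\le u\le u_\alpha}\sqrt{e^u-1}\int_0^u\frac{a(u-w)}{\sqrt{e^w-1}}\,dw .$$

**Theorem 3.5.** *For the perceptron, $Q(\alpha,\beta)\le Q_\infty(\alpha)$ for all $\beta\ge\alpha$, and the following are equivalent.*

(a) $\beta\ge\beta_c(\alpha)$.

(b) $Q(\alpha,\beta)=Q_\infty(\alpha)$.

(c) *Some sequence of algorithms has $d^{-1}\log\mathrm{Vol}_n\to-\alpha\log2$ in probability.*

*As $\alpha\to0$, we have $\beta_c(\alpha)\sim2\alpha$. As $\alpha\to\infty$, with $\varepsilon=\mathrm{err}(Q_\infty(\alpha))$,*
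$$\alpha\sim\log_2\frac1\varepsilon,\qquad\beta_c(\alpha)\sim\frac1{2\varepsilon\log2}.$$

Passive learning gives a useful comparison. Even if every point is labelled, error $\varepsilon$ requires about $0.442\,d/\varepsilon$ points [2, 15]. Theorem 3.5 shows that about $0.721\,d/\varepsilon$ points suffice to reach the same error with the smallest possible number of labels, which is about $d\log_2(1/\varepsilon)$. Here $d\to\infty$ first and then $\varepsilon\to0$.

## 4. Proof Outline

Removing an observation from the middle of an adaptive experiment changes all later choices. We therefore use only the last-step form of the leave-one-out method, in which a new point is compared with the posterior built before it was chosen.

**Typical directions.** A random projection of the posterior is nearly Gaussian, an idea going back to Sudakov [22]. Log-concavity makes the failure probability $e^{-cd}$. Failure at $\sqrt d$ steps then has probability $e^{-cd^{3/2}}$, while there are only $e^{O(d\log d)}$ possible query sequences. Thus no algorithm can select many atypical points.

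**A Gaussian side channel.** We track the information that a further observation $\sqrt\lambda\,\theta+W$ would carry. Each label lowers it by an amount determined by the score of the selected point. Varying both the sample size and a side channel follows Reeves and Pfister [17] and the Hamilton–Jacobi approach of Chen and Xia [5], which concern independent designs. Here the resulting equation holds along each realization of an adaptive experiment. A Legendre transform in $\lambda$ turns it into the fixed point equation for the overlap.

**Conservation of margins.** The margins $z_i$ never change, and their empirical measure tends to $\beta\gamma_1$. The margins of the labelled and unlabelled points are both described by Gaussian smoothing of scores. Inverting the smoothing gives $\nu_q\le\beta\gamma_q$. Conversely, an algorithm can carry out a plan by reserving points at a grid of overlap levels. Theorem 3.4 follows from a comparison of tail masses, similar to the barrier arguments for branching Brownian motion with selection [10].

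## 5. Discussion and Open Questions

(i) *Other priors.* Our proof uses log-concavity for concentration and for the continuity of the overlap. For binary or sparse weights the overlap can jump, and the program would have to change.

(ii) *Computation.* Our algorithms use exact posterior means and variances. We do not prove that the message-passing approximation of [8] computes the means accurately on actively selected data.

(iii) *Known labels.* We do not prove the large deviation formula of [8], which describes the best subset when all labels are known in advance.

(iv) *Other label models.* For ordinal labels, $j_q$ can have several peaks. Theorem 3.3 still applies, but we do not know when a single algorithm is optimal at all budgets.

## Appendix A. Proofs of the main theorems

### A.1. Limit trajectories

Let $L_t=\{i_1,\dots,i_t\}$, and let $\omega_s=\langle x_{i_s},m_{s-1}\rangle$ be the score of the $s$-th query when it is made. For a set $C$ of indices, define
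$$M(C)=\frac1d\sum_{i\in C}\delta_{z_i},\qquad S_t(C)=\frac1d\sum_{i\in C}\delta_{\langle x_i,m_t\rangle},\qquad\Lambda^d=\frac1d\sum_{s=1}^N\delta_{(s/d,\,\omega_s)} .$$
A *probe* consists, for each $d$, of a stopping time $T$ and an $\mathcal F_T$-measurable set $C$ disjoint from $L_T$.

**Proposition A.1.** *Fix a sequence of algorithms and countably many probes. Every subsequence of dimensions has a further subsequence on which the following holds almost surely. From any of its subsequences one can extract another along which $q_{\lfloor td\rfloor}\to q(t)$ uniformly on $[0,\beta]$ and $\Lambda^d\to\Lambda$. With*
$$\rho_t=\int_{[0,t]\times\mathbb R}P_{q(t)-q(s)}\delta_\omega\;\Lambda(ds,d\omega),$$
*the limit has these properties.*

(i) *The first marginal of $\Lambda$ is Lebesgue measure on $[0,\beta]$. The function $q$ is strictly increasing and 1-Lipschitz, with $q(0)=0$ and $q(\beta)<1$.*

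(ii) $\rho_t(j_{q(t)})=q(t)$ *for all $t$.*

(iii) $\rho_t\le\beta\gamma_{q(t)}$ *for all $t$.*

(iv) *We have $M(L_N)\to\beta\gamma_1$, and $M(L_T)\to P_{1-q(t)}\rho_t$ whenever $T/d\to t$. For each probe with $T/d\to t$, the measure $S_T(C)$ converges if and only if $M(C)$ does. In that case $\lim M(C)=P_{1-q(t)}\lim S_T(C)$.*

(v) *Uniformly in $t$,*
$$-d^{-1}\log\mathrm{Vol}_{\lfloor td\rfloor}\to\int_{[0,t]\times\mathbb R}H(1-q(s),\omega)\,\Lambda(ds,d\omega).$$

We call $(q,\Lambda)$ a *limit trajectory*. By the subsequence criterion, a limit or an asymptotic bound holds in probability if it holds along every limit trajectory. The proposition is proved in Appendix B.

### A.2. Proof of Theorem 3.3

*Part (i).* Take a limit trajectory. Let $\nu$ be the image of $\Lambda$, restricted to $[0,\alpha]\times\mathbb R$, under $(s,\omega)\mapsto(q(s),\omega)$. Since $q$ is strictly increasing, $\nu_{q(t)}=\rho_t$ for $t\le\alpha$. For $r>q(\alpha)$ we have $\nu_r=P_{r-q(\alpha)}\rho_\alpha$. By Proposition A.1(ii) and (iii), $\nu$ is a plan of mass $\alpha$ that reaches $q(\alpha)$. Hence $q(\alpha)\le Q$.

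*A plan with slack.* By Lemma 3.1(c), the function $q\mapsto\beta\gamma_q(j_q)-q$ is strictly decreasing. It vanishes at $q_\beta$, so $Q\le q_\beta$. Also $Q>0$, as the plan $\alpha\delta_{(0,0)}$ shows.

Fix $q^*\in(0,Q)$ and $\eta\in(0,1)$. Take a plan $\tilde\nu$ of mass at most $\alpha$ that reaches $q^*$, and put $\nu=(1-\eta)\tilde\nu+\eta\beta\delta_{(0,0)}$. Then $\nu$ is a plan, and
$$|\nu|\le\alpha+\eta\beta,\qquad\nu_q(j_q)\ge q+c_*\quad(0\le q\le q^*), \tag{A.1}$$
where $c_*=\eta(\beta\gamma_{q^*}(j_{q^*})-q^*)>0$. Like every plan, it satisfies
$$\nu_{q'}\ge P_{q'-q}\nu_q\qquad(q\le q'). \tag{A.2}$$

*Part (ii).* By (A.1) and the uniform continuity of $j$, there is a grid $0=r_0<\dots<r_J=q^*$ with
$$(P_{r_{k+1}-r_k}\nu_{r_k})(j_{r_{k+1}})>r_{k+1},\qquad0\le k<J. \tag{A.3}$$
Put $\Delta_0=\nu_0$ and $\Delta_k=\nu_{r_k}-P_{r_k-r_{k-1}}\nu_{r_{k-1}}\ge0$.

The algorithm maintains a growing set of *reserved* points, initially empty, and labels only reserved points during stages $0,\dots,J-1$. Set $T_0=0$. Stage $k$ starts at time $T_k$ and has two steps.

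1. Among the subsets $C$ of the unreserved points, choose one for which $S_{T_k}(C)$ is closest to $\Delta_k$ in the bounded Lipschitz metric. Reserve it, and let $C_k$ be the set of all points reserved so far.
2. Label the unlabelled points of $C_k$ in index order. Stop at the first time $T_{k+1}\ge T_k$ at which either $q_t\ge r_{k+1}$ or all of $C_k$ is labelled.

After the last stage, label the remaining points in index order.

As probes, take the unreserved set and the newly reserved set at each time $T_k$. Consider a limit trajectory along which $T_k/d\to t_k$ for all $k$. We show by induction that $q(t_k)=r_k$ and $M(C_k)\to P_{1-r_k}\nu_{r_k}$.

Suppose $q(t_k)=r_k$ and that the claim about $C_{k-1}$ holds. By Proposition A.1(iv), the score measure of the unreserved points converges to
$$U=\beta\gamma_{r_k}-P_{r_k-r_{k-1}}\nu_{r_{k-1}},$$
where the second term is absent if $k=0$. Since $\nu$ is a plan, $U\ge\Delta_k$.

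It follows that some subsets of the unreserved points have score measures converging to $\Delta_k$. To see this, cover most of the mass of $U$ by finitely many short intervals with $U$-null endpoints, and take the appropriate number of points from each. The subsets chosen in step 1 therefore have the same limit. Proposition A.1(iv) now gives $M(C_k)\to P_{1-r_k}\nu_{r_k}$.

Put $r=q(t_{k+1})$. Uniform convergence and the stopping rule give $r\in[r_k,r_{k+1}]$. Suppose $r<r_{k+1}$. Then $L_{T_{k+1}}=C_k$ for all large $d$. By Proposition A.1(iv) and injectivity, $\rho_{t_{k+1}}=P_{r-r_k}\nu_{r_k}$. Proposition A.1(ii), Lemma 3.1(c) and (A.3) give
$$r=(P_{r-r_k}\nu_{r_k})(j_r)\ge(P_{r_{k+1}-r_k}\nu_{r_k})(j_{r_{k+1}})>r_{k+1},$$
a contradiction. This completes the induction.

Thus $q(t_J)=q^*$. Only points of $C_{J-1}$ are labelled by time $T_J$, so $t_J\le\alpha+\eta\beta$. Since $q$ is increasing and 1-Lipschitz, $q(\alpha)\ge q^*-\eta\beta$. Letting $q^*\uparrow Q$ and $\eta\downarrow0$ sufficiently slowly with $d$ proves (ii).

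*Part (iii).* For a given algorithm, the smallest estimation risk is $\mathbb E v_n$, and $0\le v_n\le1$. The first claim follows from (i) and (ii).

Given $\mathcal F_n$, the smallest test error is $1-\mathbb E_x\max_y\int\ell_y(\langle x,\theta\rangle)\,\mu_n(d\theta)$, where $x$ is a fresh point. By Lemma B.1(b) and (B.3) below, this equals
$$1-\mathbb E_x\max_yp_y(v_n,\langle x,m_n\rangle)+o_P(1).$$
Also $|m_n|^2/d+v_n=\mathbb E[|\theta|^2/d\mid\mathcal F_n]\to1$ in probability. Hence the conditional test error is $\mathrm{err}(q_n)+o_P(1)$. The function $\mathrm{err}$ is continuous, and it is nonincreasing by Jensen's inequality. The second claim follows.

*Part (iv).* A limit trajectory of the algorithms in (ii) has $q(\alpha)=Q$. By the proof of (i), it gives a plan that attains the supremum. If $\alpha<\beta$, then $j>0$ implies that every plan of mass at most $\alpha$ has
$$\nu_{q_\beta}(j_{q_\beta})<\beta\gamma_{q_\beta}(j_{q_\beta})=q_\beta.$$
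No such plan reaches $q_\beta$. ∎

### A.3. Proof of Theorem 3.4

The function $\psi$ is even and strictly decreasing on $[0,\infty)$. Indeed, let $\chi=\phi/(1-\Phi)$, so that $\chi'(x)=1-\operatorname{Var}(Z\mid Z>x)\in(0,1)$. Then $\psi(x)=\chi(x)\chi(-x)$, and
$$(\log\psi)'(x)=\chi(x)-\chi(-x)-2x<0\qquad(x>0). \tag{A.4}$$

*The recursion.* Take a limit trajectory, using as probes the unlabelled set and the selected set at the start of each batch. Suppose $q(k\kappa)=r_k$ and $\rho_{k\kappa}=\zeta_k^-$, which holds for $k=0$.

By Proposition A.1(iv), the scores of the unlabelled points converge to $\beta\gamma_{r_k}-\zeta_k^-$. For $k\ge1$ this measure has no atoms, and for $k=0$ all scores are zero. In both cases the scores of the selected batch converge to $\zeta_k-\zeta_k^-$.

The margin measure of the labelled set at the end of the batch therefore converges to $P_{1-r_k}\zeta_k$. With $t=(k+1)\kappa$, injectivity gives $\rho_t=P_{q(t)-r_k}\zeta_k$. By Proposition A.1(ii) and uniqueness in (3.1), $q(t)=r_{k+1}$ and $\rho_t=\zeta_{k+1}^-$.

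This proves the first assertion. It also shows that $0<r_{k+1}-r_k\le\kappa$. By Theorem 3.3(i), $r_{\lfloor\alpha/\kappa\rfloor}\le Q$.

*Optimality.* Take $\nu$ as in (A.1), and let $\kappa\le c_*$. Let $\mathcal G$ be the set of bounded continuous $g\ge0$ that are nondecreasing functions of $|\omega-b|$. The Gaussian measure of an interval centred at $b$ decreases as the mean moves away from $b$. Hence $P_v\mathcal G\subset\mathcal G$ for all $v\ge0$.

We prove by induction that, as long as $r_k\le q^*$,
$$(k+1)\kappa\le|\nu_{r_k}|,\qquad\zeta_k(g)\le\nu_{r_k}(g)\quad\text{for all }g\in\mathcal G. \tag{A.5}$$
The preceding step and (A.2) give $\zeta_k^-(g)\le\nu_{r_k}(g)$ on $\mathcal G$. For $k=0$ this is trivial.

Put $j^*=j_{r_k}(b)\le1$. By (3.2) and (A.4), the function $g=j^*-j_{r_k}$ belongs to $\mathcal G$. Since $|\zeta_k^-|=k\kappa$ and $\zeta_k^-(j_{r_k})=r_k$,
$$r_k+c_*\le j^*|\nu_{r_k}|-\nu_{r_k}(g)\le j^*|\nu_{r_k}|-\zeta_k^-(g)=j^*(|\nu_{r_k}|-k\kappa)+r_k .$$
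Thus $|\nu_{r_k}|\ge(k+1)\kappa$. In particular $(k+1)\kappa\le\beta$, so the recursion continues.

For $k=0$, both $\zeta_0$ and $\nu_0$ are multiples of $\delta_0$, and (A.5) follows. For $k\ge1$, write $B_R=\{|\omega-b|\le R\}$. The measure $\zeta_k$ equals $\beta\gamma_{r_k}$ on some interval $B_{R_k}$ and equals $\zeta_k^-$ outside it. For $R\ge R_k$,
$$\zeta_k(B_R^c)=\zeta_k^-(B_R^c)\le\nu_{r_k}(B_R^c).$$
For $R<R_k$, the definition of a plan gives
$$\zeta_k(B_R^c)=(k+1)\kappa-\beta\gamma_{r_k}(B_R)\le|\nu_{r_k}|-\nu_{r_k}(B_R)=\nu_{r_k}(B_R^c).$$
Each $g\in\mathcal G$ is a nonnegative constant plus a positive mixture of the indicators of the sets $B_R^c$. This proves (A.5).

It follows that $r_k>q^*$ for some $k$ with $k\kappa\le\alpha+\eta\beta$. Since the increments of $r_k$ lie in $(0,\kappa]$, we get $r_{\lfloor\alpha/\kappa\rfloor}\ge q^*-\eta\beta-\kappa$. Let $\kappa\downarrow0$, then $\eta\downarrow0$ and $q^*\uparrow Q$. ∎

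### A.4. Proof of Theorem 3.5

*The kernel.* By (A.4) and the Gaussian decay of $\psi$, the derivative $\psi''$ is bounded. Hence $K(w)=P_{e^w-1}\psi(0)$ is continuously differentiable. It decreases from $K(0)=2/\pi$ to zero.

Writing $(1+t)^{-1}=\int_0^\infty e^{-s(1+t)}ds$ gives
$$\int_0^\infty\frac{e^{-x^2/2t}}{\sqrt{2\pi t}}\,\frac{dt}{1+t}=\int_0^\infty e^{-r^2/2-|x|r}\,dr=\frac{1-\Phi(|x|)}{\phi(x)}.$$
Therefore $\int_0^\infty K=2\int_0^\infty\phi/\Phi=2\log2$. So $f=-K'/K(0)$ is a probability density on $[0,\infty)$ with mean $2\log2/K(0)$.

Equation (3.3) is equivalent to its derivative, the renewal equation $a=e^{-u}/K(0)+f*a$. This has a unique continuous solution, which is positive. The key renewal theorem [11, Chapter XI] says that if the forcing term is integrable and decreasing, then the solution converges to the integral of that term divided by the mean of $f$. Thus $a(u)\to1/(2\log2)$. Put $A(u)=\int_0^ua$.

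*Queries at score zero.* If $q=1-e^{-u}$ and $s=1-e^{-w}\le q$, then (3.2) gives $P_{q-s}j_q(0)=K(u-w)$. Let $\nu^0$ be the image of $a(w)\,dw$ on $[0,u_\alpha]$ under $w\mapsto(1-e^{-w},0)$. It has mass $\alpha$, and (3.3) says that $\nu^0_q(j_q)=q$ for $q\le Q_\infty(\alpha)$.

For such $q>0$, the density of $\nu^0_q$ with respect to $\gamma_q$ is
$$\int_{s<q}\sqrt{\frac q{q-s}}\,\exp\Big(-\frac{\omega^2}2\Big(\frac1{q-s}-\frac1q\Big)\Big)\,\nu^0(ds,\mathbb R).$$
Its supremum is its limit as $\omega\to0$, namely
$$B(u)=\sqrt{e^u-1}\int_0^u\frac{a(u-w)}{\sqrt{e^w-1}}\,dw.$$
For larger $q$, the constraint in Definition 3.2 is inherited by applying the heat semigroup. Hence $\nu^0$ is a plan if and only if (a) holds. In that case $Q\ge Q_\infty$.

*Comparison.* Take any limit trajectory. Let $u^*=-\log(1-q(\alpha))$. For $u\le u^*$, define $t(u)$ by $q(t(u))=1-e^{-u}$. Proposition A.1(ii) reads
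$$1-e^{-u}=\int_0^uK(u-w)\,dt(w)-E(u),$$
where, with $r=1-e^{-u}$,
$$E(u)=\int_{[0,t(u)]\times\mathbb R}\big[P_{r-q(s)}j_r(0)-P_{r-q(s)}j_r(\omega)\big]\,\Lambda(ds,d\omega).$$
By (A.4), the integrand is nonnegative and vanishes only at $\omega=0$.

Put $D=t-A$. Subtracting (3.3) and integrating by parts gives $D=E/K(0)+f*D$ on $[0,u^*]$. Iteration yields $D=\sum_{k\ge0}f^{*k}*E/K(0)$. In particular,
$$\alpha-A(u^*)=D(u^*)\ge E(u^*)/K(0)\ge0 .$$
So $q(\alpha)\le Q_\infty$, and Theorem 3.3(ii) gives $Q\le Q_\infty$. This also proves that (a) implies (b).

The same formulas show that $q(\alpha)=Q_\infty$ if and only if the restriction of $\Lambda$ to $[0,\alpha]\times\mathbb R$ is carried by $\{\omega=0\}$. In that case $D\equiv0$, so the plan constructed in the proof of Theorem 3.3(i) is $\nu^0$, and (a) holds.

We have $H(v,\omega)\le\log2$, with equality only at $\omega=0$. By Proposition A.1(v), the condition on $\Lambda$ is therefore equivalent to $d^{-1}\log\mathrm{Vol}_n\to-\alpha\log2$ along the trajectory. If (b) holds, every limit trajectory of the algorithms in Theorem 3.3(ii) satisfies this condition, which gives (c). If (c) holds, some limit trajectory satisfies it, which gives (a).

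*Asymptotics.* As $u\to0$, we have $B(u)\sim2a(0)u\sim2A(u)$. As $u\to\infty$, dominated convergence and $\int_0^\infty(e^w-1)^{-1/2}dw=\pi$ give
$$A(u)\sim\frac u{2\log2},\qquad B(u)\sim\frac{\pi e^{u/2}}{2\log2}.$$
The running maximum of the continuous function $B$ has the same asymptotics in both limits. Finally, $\sin(\pi\varepsilon)=e^{-u_\alpha/2}$. ∎

## Appendix B. Proof of Proposition A.1

### B.1. Facts about log-concave posteriors

Let $\mu$ have a log-concave density with respect to $N(0,I_d)$, as every $\mu_t$ does. Let $\theta\sim\mu$, let $W\sim N(0,I_d)$ be independent, and put $Y=\sqrt\lambda\,\theta+W$. Write $m_\lambda(Y)$ and $\Sigma_\lambda(Y)$ for the conditional mean and covariance of $\theta$. Put $v(\lambda)=d^{-1}\mathbb E\operatorname{tr}\Sigma_\lambda$ and $I(\lambda)=d^{-1}I(\theta;Y)$. We use three published results.

**(F1)** A law whose density is $e^{-c|\theta|^2/2}$ times a log-concave function satisfies the Poincaré inequality $\operatorname{Var}F\le c^{-1}\mathbb E|\nabla F|^2$ [4]. In particular, $\Sigma_\lambda\preceq I_d/(1+\lambda)$.

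**(F2)** We have $I'=v/2$ [13] and $v'=-d^{-1}\mathbb E\operatorname{tr}\Sigma_\lambda^2$ [16].

**(F3)** If $Y\in\mathbb R^d$ has a log-concave density $f$ with entropy $h(f)$, then $\mathbb P(|\log f(Y)+h(f)|\ge t\sqrt d)\le2e^{-ct}$ for a universal $c>0$ [3].

By (F1), (F2) and Cauchy–Schwarz, $v^2\le-v'\le v/(1+\lambda)$. Hence
$$v\text{ is 1-Lipschitz},\qquad(1+\lambda)v(\lambda)\ \text{ and }\ 1/v(\lambda)-\lambda\ \text{ are nondecreasing}. \tag{B.1}$$

Since $\nabla m_\lambda=\sqrt\lambda\,\Sigma_\lambda$, the Jacobians of $m_\lambda(Y)$ and $\theta-m_\lambda(Y)$ with respect to $(\theta,W)$ are
$$(\lambda\Sigma_\lambda,\ \sqrt\lambda\,\Sigma_\lambda)\qquad\text{and}\qquad(I_d-\lambda\Sigma_\lambda,\ -\sqrt\lambda\,\Sigma_\lambda).$$
Both have operator norm at most one, by (F1). Applying (F1) to $|\theta-m_\lambda(Y)|^2$ gives
$$\operatorname{Var}(d^{-1}\operatorname{tr}\Sigma_\lambda(Y))\le d^{-2}\operatorname{Var}|\theta-m_\lambda(Y)|^2\le4/d. \tag{B.2}$$
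For $\mu=\mu_t$, we write $v_t(\lambda)$, $I_t(\lambda)$, $m_{t,\lambda}$ and $\Sigma_{t,\lambda}$.

We also need a lower bound on the variance. Given the pool and the seed, $\mathrm{Vol}_N$ is the probability of the observed label sequence. So with probability at least $1-e^{-d}$,
$$\mathrm{Vol}_t\ge\mathrm{Vol}_N\ge|\mathcal Y|^{-N}e^{-d}\qquad\text{for all }t.$$
On this event $\mu_t$ has density at most $(2\pi)^{-d/2}|\mathcal Y|^Ne^d$. Its entropy is at most $\frac d2\log(2\pi ev_t)$. Comparing the two bounds and using (B.1), we find that with probability tending to one,
$$v_t(\lambda)\ge c_0/(1+\lambda)\quad\text{for all }t,\lambda,\qquad c_0=e^{-4}|\mathcal Y|^{-2\beta}. \tag{B.3}$$

### B.2. Adaptively selected points are typical

**Lemma B.1.** *Let $V\in\mathbb R^d$ be centred and satisfy the Poincaré inequality with constant one. Put $\tau=\mathbb E|V|^2/d$. Fix $m\in\mathbb R^d$ and let $x\sim N(0,I_d/d)$ be independent. Below, $\mathbb E$ does not integrate over $x$.*

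(a) *Let $h$ be $L$-Lipschitz, and let $w$ be a random variable with $|w|\le1$, possibly dependent on $V$. Outside a set of $x$ of probability at most $4e^{-d\varepsilon^2/2}$,*
$$\big|\mathbb E[w\,h(\langle x,m+V\rangle)]-\mathbb E[w]\,P_\tau h(\langle x,m\rangle)\big|\le L(2\varepsilon+3/\sqrt d).$$

(b) *If $\tau\ge c>0$, then outside a set of probability $Ce^{-c'd}$,*
$$|\mathbb E\,\ell_y(\langle x,m+V\rangle)-p_y(\tau,\langle x,m\rangle)|\le\varepsilon.$$
*The constants depend only on $c$ and $\varepsilon$.*

*Proof.* Choose a unit vector $e$ with $m=|m|e$. Write $x=\xi e+x'$ with $x'\perp e$, and let $V'$ be the projection of $V$ orthogonal to $e$. The Poincaré inequality gives $\operatorname{Cov}V\preceq I_d$ and $\operatorname{Var}|V|\le1$.

Replacing $\langle x,V\rangle$ by $\langle x',V\rangle$ changes the first expectation by at most $L|\xi|$. Also $\mathbb P(|\xi|>\varepsilon)\le2e^{-d\varepsilon^2/2}$.

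For fixed $\xi$, the function $x'\mapsto\mathbb E[w\,h(\xi|m|+\langle x',V\rangle)]$ is $L$-Lipschitz. By Gaussian concentration, it is within $L\varepsilon$ of its mean outside probability $2e^{-d\varepsilon^2/2}$. That mean is $\mathbb E[w\,h(\xi|m|+Z|V'|/\sqrt d)]$, with $Z$ independent. Now
$$\mathbb E(|V|-\sqrt{\tau d})^2\le2\operatorname{Var}|V|\le2,\qquad\mathbb E\big||V|-|V'|\big|\le\mathbb E|\langle e,V\rangle|\le1.$$
So replacing $|V'|/\sqrt d$ by $\sqrt\tau$ costs at most $3L/\sqrt d$. This proves (a).

For (b), note that $\ell_y$ is unimodal, so it has total variation at most two. Its upper and lower $L$-Lipschitz envelopes differ by at most its oscillation on $[z-1/L,z+1/L]$. Their difference thus has integral at most $4/L$. Apply (a) to both envelopes, with $w=1$ and $L$ large, and use that $\gamma_\tau$ has density at most $c^{-1/2}$. ∎

A *record* is a sequence $\mathbf r=(i_1,y_1,\dots,i_t,y_t)$ of distinct indices with labels. Together with the feature vectors it lists, it determines a posterior $\mu_{\mathbf r}$. For a record of zero likelihood, we take the exceptional sets below to be empty.

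**Lemma B.2.** *Let $\Xi$ be independent of the pool. For each record $\mathbf r$, let $\mathcal B_{\mathbf r}\subset\mathbb R^d$ be determined by $\Xi$, $\mathbf r$ and the feature vectors listed in $\mathbf r$. Suppose its $N(0,I_d/d)$-measure is at most $Ce^{-cd}$. With probability tending to one, both of the following hold.*

(a) *Along every record, there are at most $\sqrt d$ steps $s$ at which $x_{i_s}$ lies in the set associated with the first $s-1$ steps.*

(b) *For every record $\mathbf r$, at most $\sqrt d$ indices outside $\mathbf r$ have $x_i\in\mathcal B_{\mathbf r}$.*

*Proof.* Fix a record and a set of $k=\lceil\sqrt d\rceil$ steps or outside indices. Reveal $\Xi$ and then the feature vectors one at a time, in the order of the record. The probability that all $k$ vectors are exceptional is at most $(Ce^{-cd})^k$. There are at most $(N+1)(N|\mathcal Y|)^N2^N=e^{O(d\log d)}$ choices of the record and the set. A union bound finishes the proof. ∎

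**Lemma B.3.** *For each record $\mathbf r$, let $V_{\mathbf r}$ be a 1-Lipschitz function of $(\theta,W)$ that is centred under $\mu_{\mathbf r}\otimes N(0,I_d)$. Let $\tau_{\mathbf r}=d^{-1}\mathbb E|V_{\mathbf r}|^2$ under this law. Let $h_{\mathbf r}$ be $L$-Lipschitz, with $|h_{\mathbf r}|\le L$. Suppose both functions are determined by $\mathbf r$ and its feature vectors. Writing $\mathbf r$ for the algorithm's record after $s-1$ steps, put*
$$\xi_s=h_{\mathbf r}(\omega_s+\langle x_{i_s},V_{\mathbf r}\rangle)-P_{\tau_{\mathbf r}}h_{\mathbf r}(\omega_s).$$
*Then $\max_{t\le N}d^{-1}|\sum_{s\le t}\xi_s|\to0$ in probability.*

*Proof.* Put $D_t=\sum_{s\le t}\xi_s$. The variable $w=D_{s-1}/(2LN)$ is bounded by one. It is a function of $(\theta,W)$ determined by $\mathbf r$ and its feature vectors. Let $\mathcal B_{\mathbf r}$ be the exceptional set of Lemma B.1(a) for this weight.

Given $\mathcal F_{s-1}$, the vector $x_{i_s}$ is known and $(\theta,W)$ has law $\mu_{\mathbf r}\otimes N(0,I_d)$. If $x_{i_s}\notin\mathcal B_{\mathbf r}$, then
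$$|\mathbb E[D_{s-1}\xi_s\mid\mathcal F_{s-1}]|\le2L^2N(2\varepsilon+3/\sqrt d).$$
The left side is always at most $4L^2N$. Expanding the square and applying Lemma B.2(a) gives
$$\max_t\mathbb ED_t^2\le8L^2N^2\varepsilon+o(d^2).$$
Since $\varepsilon$ is arbitrary, $\max_t\mathbb ED_t^2=o(d^2)$. The increments of $D_t$ are bounded, so a fine fixed grid of values of $t/d$ gives the uniform statement. ∎

### B.3. Margins and information

**Lemma B.4.** *Let $h$ be bounded and Lipschitz, and let $(T,C)$ be a probe. In probability,*
$$M(L_N)(h)\to\beta\gamma_1(h),\qquad\max_t\Big|M(L_t)(h)-\frac1d\sum_{s\le t}P_{v_{s-1}}h(\omega_s)\Big|\to0,$$
*and $M(C)(h)-S_T(C)(P_{v_T}h)\to0$.*

*Proof.* Given $\theta$, the margins are i.i.d. $N(0,|\theta|^2/d)$, which proves the first limit. The second is Lemma B.3 with $V_{\mathbf r}$ equal to $\theta$ minus the mean of $\mu_{\mathbf r}$.

For the third, let $X$ be the matrix of the pool, so that $\|X\|_{\rm op}=O_P(1)$. Given $\mathcal F_T$, we have $\theta\sim\mu_T$. By (F1),
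$$\operatorname{Var}(M(C)(h)\mid\mathcal F_T)\le d^{-2}\operatorname{Lip}(h)^2N\|X\|_{\rm op}^2=o_P(1).$$
By Lemma B.1(a) with $w=1$ and Lemma B.2(b), the conditional mean is $S_T(C)(P_{v_T}h)+o_P(1)$. ∎

For $0<u\le v\le1$, define
$$\Gamma(v,u,\omega)=H(v,\omega)-P_{v-u}[H(u,\cdot)](\omega).$$
Concavity of entropy gives $0\le\Gamma\le\log|\mathcal Y|$. By Lemma 3.1(a), $\Gamma$ is uniformly continuous when $u$ is bounded below.

**Lemma B.5.** *For each fixed $\lambda>0$, uniformly in $t\le N$,*
$$-\frac1d\log\mathrm{Vol}_t=\frac1d\sum_{s\le t}H(v_{s-1},\omega_s)+o_P(1), \tag{B.4}$$
$$I_t(\lambda)=\frac12\log(1+\lambda)-\frac1d\sum_{s\le t}\Gamma(v_{s-1},v_{s-1}(\lambda),\omega_s)+o_P(1). \tag{B.5}$$

*Proof.* Introduce $Y=\sqrt\lambda\,\theta+W$, which the algorithm does not observe. Let $\pi_s$ be the law of $y_{i_s}$ given $\mathcal F_{s-1}$, and let $\pi_s^Y$ be its law given $\mathcal F_{s-1}$ and $Y$. Write $\mathsf H$ for Shannon entropy.

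The variables $\log\pi_s(y_{i_s})+\mathsf H(\pi_s)$ are martingale differences with bounded second moments. So are the corresponding variables for $\pi_s^Y$, in the filtration enlarged by $Y$. By Doob's inequality, all their partial sums are $O_P(\sqrt d)$, uniformly in $t$.

Lemmas B.1(b) and B.2(a), together with (B.3), give
$$\frac1d\sum_{s\le N}|\mathsf H(\pi_s)-H(v_{s-1},\omega_s)|\to0\quad\text{in probability}. \tag{B.6}$$
Since $\mathrm{Vol}_t=\prod_{s\le t}\pi_s(y_{i_s})$, this proves (B.4).

Let $f_t$ be the density of $Y$ given $\mathcal F_t$. It is log-concave, with entropy $dI_t(\lambda)+\frac d2\log(2\pi e)$. Bayes' formula gives
$$\frac{f_s(Y)}{f_{s-1}(Y)}=\frac{\pi_s^Y(y_{i_s})}{\pi_s(y_{i_s})}.$$
Take logarithms and sum. Apply (F3) with a union bound over $t$. Uniformly in $t$, we obtain
$$I_0(\lambda)-I_t(\lambda)=\frac1d\sum_{s\le t}\big(\mathsf H(\pi_s)-\mathsf H(\pi_s^Y)\big)+o_P(1). \tag{B.7}$$

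Now apply Lemmas B.1(b) and B.2(a) to the posteriors given $Y$. This is allowed with $\Xi=Y$, because $Y$ is independent of the pool. By (B.2) and (B.3), we may replace $d^{-1}\operatorname{tr}\Sigma_{s-1,\lambda}(Y)$ by $v_{s-1}(\lambda)$ in the average over $s$. Thus
$$\frac1d\sum_{s\le N}\big|\mathsf H(\pi_s^Y)-H\big(v_{s-1}(\lambda),\langle x_{i_s},m_{s-1,\lambda}(Y)\rangle\big)\big|\to0\quad\text{in probability}.$$

Finally, apply Lemma B.3 with
$$V=m_{s-1,\lambda}(Y)-m_{s-1},\qquad h=H\big(\max\{v_{s-1}(\lambda),c_0/(1+\lambda)\},\,\cdot\,\big).$$
Here $\tau=v_{s-1}-v_{s-1}(\lambda)$. By (B.3), the maximum equals $v_{s-1}(\lambda)$ for all $s$ with probability tending to one. We may therefore replace $\mathsf H(\pi_s^Y)$ in (B.7) by
$$P_{v_{s-1}-v_{s-1}(\lambda)}[H(v_{s-1}(\lambda),\cdot)](\omega_s).$$
Together with (B.6) and $I_0(\lambda)=\frac12\log(1+\lambda)$, this proves (B.5). ∎

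### B.4. Passage to the limit

Fix a countable family of compactly supported Lipschitz functions that is dense in $C_0(\mathbb R)$. Add to the probes the set of all unlabelled points at time $\lfloor td\rfloor$, for each rational $t\in[0,\beta]$.

Pass to a subsequence along which, almost surely, (B.3) holds eventually, Lemma B.4 holds for all these functions and probes, and Lemma B.5 holds for all rational $\lambda$. Fix such a realization. The rest of the argument is deterministic.

*Compactness.* Lemma B.4 gives $d^{-1}\sum_{s\le N}P_{v_{s-1}}\delta_{\omega_s}\to\beta\gamma_1$. Since $v_{s-1}\le1$, the measures $\Lambda^d$ are tight. Extract a limit $\Lambda$. Its first marginal is Lebesgue measure.

The functions $I_{\lfloor td\rfloor}(\lambda)$ are $\frac12$-Lipschitz in $\lambda$. By (B.5), they are Lipschitz in $t$ up to an error $o(1)$. Extract a locally uniform limit $I(t,\lambda)$. By (F2) and (B.1),
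$$\big|v_t(\lambda)-2\eta^{-1}(I_t(\lambda+\eta)-I_t(\lambda))\big|\le\eta\qquad(\eta>0).$$
Hence $v_{\lfloor td\rfloor}(\lambda)$ converges locally uniformly to the jointly continuous function $v(t,\lambda)=2\partial_\lambda I(t,\lambda)$. This function inherits (B.1) and (B.3). In particular, it decreases strictly to zero in $\lambda$.

Put $v(t)=v(t,0)$ and $q(t)=1-v(t)$. Then $q(0)=0$ and $q(\beta)<1$. Equation (B.4) gives (v), and (B.5) gives
$$I(t,\lambda)=\frac12\log(1+\lambda)-\int_{[0,t]\times\mathbb R}\Gamma(v(s),v(s,\lambda),\omega)\,\Lambda(ds,d\omega). \tag{B.8}$$
Since $\Gamma\ge0$ and $I(t,0)=0$, the function $v(t)$ is nonincreasing.

*Proof of (ii).* Fix $\bar t>0$ and $u\in(0,v(\bar t)]$. For $t\le\bar t$, let $\lambda(t)\ge0$ be the unique solution of $v(t,\lambda)=u$. It is continuous in $t$. Define
$$R_t(u)=\max_{\lambda\ge0}\{I(t,\lambda)-\lambda u/2\}.$$
The maximum is attained at $\lambda(t)$, and $R_0(u)=\frac12(u-1-\log u)$. For $t<t'\le\bar t$,
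$$I(t',\lambda(t))-I(t,\lambda(t))\le R_{t'}(u)-R_t(u)\le I(t',\lambda(t'))-I(t,\lambda(t')).$$
Insert (B.8) and sum over a partition of $[0,\bar t]$. As the mesh tends to zero, $v(s,\lambda(t))\to u$ uniformly for $s$ and $t$ in the same cell. Therefore
$$R_{\bar t}(u)=\frac12(u-1-\log u)-\int_{[0,\bar t]\times\mathbb R}\Gamma(v(s),u,\omega)\,\Lambda(ds,d\omega). \tag{B.9}$$

By (B.1), $\lambda(\bar t)\le1/u-1/v(\bar t)$. By concavity, $I(\bar t,\lambda)\le\lambda v(\bar t)/2$. Hence
$$0\le R_{\bar t}(u)\le\tfrac12\big(1/u-1/v(\bar t)\big)\big(v(\bar t)-u\big).$$
So $R_{\bar t}$ has left derivative zero at $u=v(\bar t)$. Differentiating (B.9) there with Lemma 3.1(b) gives
$$0=\frac12\Big(1-\frac1{v(\bar t)}\Big)+\frac1{2v(\bar t)}\int_{[0,\bar t]\times\mathbb R}P_{v(s)-v(\bar t)}\,j_{q(\bar t)}(\omega)\,\Lambda(ds,d\omega).$$
This is (ii).

*Proof of (i).* For $t<t'$, we have $\rho_{t'}=P_{q(t')-q(t)}\rho_t+\rho'$, where $\rho'\ge0$ has mass $t'-t$. By (ii), Lemma 3.1(c) and $j\le1$,
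$$q(t')\le q(t)+t'-t.$$
If $q(t')=q(t)$, then (ii) gives $\rho'(j_{q(t)})=0$. This contradicts $j>0$.

*Proof of (iv).* The first two statements follow from Lemma B.4. For a probe, $M(C)\le M(L_N)$, so the measures $M(C)$ are tight. The measures $P_{v_T}S_T(C)$ have the same masses and the same vague limit points, by Lemma B.4. They are therefore tight, and so are the measures $S_T(C)$. The limit points of $S_T(C)$ and $M(C)$ correspond under the injective map $P_{1-q(t)}$.

*Proof of (iii).* For rational $t$, let $C$ be the unlabelled set at time $\lfloor td\rfloor$. By (iv), $M(C)\to\beta\gamma_1-P_{1-q(t)}\rho_t$. So its score measure converges to some $U\ge0$ with
$$P_{1-q(t)}(U+\rho_t)=\beta\gamma_1=P_{1-q(t)}(\beta\gamma_{q(t)}).$$
Injectivity gives $U+\rho_t=\beta\gamma_{q(t)}$. Weak continuity in $t$ extends the inequality to all times. ∎

## Appendix C. Proof of Lemma 3.1

*(a)* Put $a_y=\mathbb E[Z\ell_y(\omega+\sqrt vZ)]=\sqrt v\,\partial_\omega p_y$, so that $j_{1-v}=\sum_ya_y^2/p_y$. This is a ratio of explained to total variance, so it is at most one. It is positive because $a_y\ne0$ for a monotone nonconstant $\ell_y$.

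Both $a_y$ and $p_y$ are uniformly continuous for $v\ge c$. Cauchy–Schwarz gives $a_y^2\le p_y$, and also
$$a_y^2\le p_y\,\mathbb E[Z^2\ell_y]\le\sqrt3\,p_y^{3/2}.$$
On the compact set $\{0\le p\le1,\ a^2\le\sqrt3p^{3/2}\}$, the function $a^2/p$ extends continuously by zero at the origin. This proves the uniform continuity of $j$. That of $H$ is immediate. Finally,
$$|\partial_\omega H|\le v^{-1/2}\sum_y\sqrt{p_y}\,|\log p_y|\le|\mathcal Y|v^{-1/2}.$$

*(b)* Each $p_y$ solves $\partial_up_y=\frac12\partial_\omega^2p_y$. Direct differentiation gives
$$\big(\partial_u-\tfrac12\partial_\omega^2\big)H=\frac12\sum_y\frac{(\partial_\omega p_y)^2}{p_y}=\frac{j_{1-u}}{2u}.$$
All these derivatives are bounded when $u$ is bounded below, because $|\partial_\omega^2p_y|\le\sqrt{2p_y}/u$. Applying $P_{v-u}$ proves the claim.

*(c)* Put $v=1-r$, and let $z\sim N(\omega,v)$ have label $y$. Let $e(\lambda)$ be the minimum mean squared error of $z$ given $y$ and $\sqrt\lambda\,z+Z$. Define $u$ by $1/u=1/v+\lambda$.

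Given only the Gaussian observation, $z\sim N(\omega',u)$, where $\omega'\sim N(\omega,v-u)$. Hence
$$P_{v-u}j_{1-u}(\omega)=1-(1/v+\lambda)\,e(\lambda).$$
By (F1) and (F2) in dimension one, applied conditionally on $y$, we have $-e'\le e/(1/v+\lambda)$. So the right side is nonincreasing in $\lambda$, which is the claimed monotonicity.

Combining this with (b) gives
$$\log|\mathcal Y|\ge\Gamma(v,u,\omega)=\int_u^v\frac{P_{v-u'}j_{1-u'}(\omega)}{2u'}\,du'\ge\frac12\log\Big(\frac vu\Big)P_{v-u}j_{1-u}(\omega).$$
Letting $u\downarrow0$ completes the proof. ∎
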